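\documentclass[11pt,a4paper]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage{microtype}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}

\title[Factorials and consecutive products]{Factorials, Polynomial Values and Consecutive Products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an integer polynomial $P$ of degree $d\geq2$ takes the value $n!$ for only $O_P((\log N)^3)$ integers $n\leq N$; the previous bound was $O_P(N^{33/34})$.  We also obtain $O_{d,\varepsilon}(N^{1/2+\varepsilon})$ uniformly in the coefficients, which settles a question of Bui, Pratt and Zaharescu.  The same gap principle counts equal products of consecutive integers when one block is long, and gives polylogarithmic bounds for the nontrivial solutions of $A!\,B!=C!$ and $n!=a_1!\cdots a_t!$.
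\end{abstract}

\maketitle

\section{Introduction}

Erd\H{o}s and Graham \cite{EG} posed several problems about the rarity of coincidences
\begin{equation}\label{eq:blocks}
 (x+1)\cdots(x+r)=(y+1)\cdots(y+s).
\end{equation}
Chojecki \cite{Cho} recently solved one of them by constructing a sequence of density one whose consecutive products are distinct.  His count of solutions of \eqref{eq:blocks} uses integral points on curves and requires short blocks.  At the opposite extreme the left side is a factorial, and one meets the classical equation $n!=P(y)$.  Let $F_P(N)$ be the number of positive integers $n\leq N$ for which it has an integer solution.

\begin{theorem}\label{thm:main}
Let $P\in\Z[Y]$ have degree $d\geq2$, and let $\varepsilon>0$.  For $N\geq2$,
\[
 F_P(N)\ll_P(\log N)^3
 \qquad\text{and}\qquad
 F_P(N)\ll_{d,\varepsilon}N^{1/2+\varepsilon}.
\]
\end{theorem}

Berend and Osgood \cite{BO} proved $F_P(N)=o(N)$ in answer to Erd\H{o}s.  Bui, Pratt and Zaharescu \cite{BPZ} reached $F_P(N)\ll_PN^{33/34}$ by Pad\'e approximation, and in their closing section asked for a power saving whose constant depends only on $d$.  Finiteness follows from the $abc$ conjecture \cite{Luca02} and is known for special classes of polynomials \cite{BH}.  A formal proof of finiteness for Brocard's case $P=Y^2-1$ has just been announced \cite{Lean1}, followed by two variants \cite{Lean2}.  For that polynomial the announced result is stronger than ours, and we do not use it.  Our theorems count solutions; they do not prove finiteness.

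The first bound extends to Hilbert's irreducibility theorem along the factorials.

\begin{corollary}\label{cor:hilbert}
If $F\in\Q[T,Y]$ is irreducible and has positive degree in $Y$, then $F(n!,Y)$ is irreducible over $\Q$ for all but $O_F((\log N)^3)$ integers $n\leq N$.
\end{corollary}

The method also allows the degree to vary, as \eqref{eq:blocks} requires.  No upper bound on $y$ is imposed in the next theorem.

\begin{theorem}\label{thm:blocks}
Let $N$ be large.
\begin{enumerate}
 \item There are $O((\log N)^4)$ integers $n\leq N$ for which $n!$ is a product of two or more consecutive integers greater than $n$.
 \item For $1\leq R\leq N$, there are $O\bigl((N/R)(\log N)^3\log\log N\bigr)$ integers that occur as the common value in \eqref{eq:blocks} with $x,y\geq0$, $x+r\leq N$, $r\geq R$ and $2\leq s\leq r/2$.
\end{enumerate}
\end{theorem}

Part (1) counts the values of $A$ in Sur\'anyi's equation $A!\,B!=C!$ with $A\leq B\leq C-2$.  The sparsity of these values was studied by Cooper and Preuss \cite{CP}; to our knowledge, even density zero was known only conditionally.  Hickerson conjectured that the more general equation
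\begin{equation}\label{eq:hickerson}
 n!=a_1!\cdots a_t!,\qquad n-2\geq a_1\geq\cdots\geq a_t\geq2,
\end{equation}
has no solution with $n>16$.  Luca \cite{Luca07} showed that the possible $n$ have density zero.  Counting the available values of $a_2!\cdots a_t!$ by means of \cite{DDRV} bounds their number up to $X$ by $\exp((\log X)^{1/2+o(1)})$.

\begin{theorem}\label{thm:products}
For large $X$, equation \eqref{eq:hickerson} is soluble for at most $(\log X)^{O(1)}$ integers $n\leq X$.  If $P\in\Z[Y]$ has at least two distinct complex roots, then $P(y)$ is a product of factorials for at most $(\log X)^{O_P(1)}$ integers $|y|\leq X$.
\end{theorem}

Our starting point is the known fact that a monic polynomial of degree $d$ has few roots modulo $q$ of size below $q^{1/d}$; see Konyagin--Steger \cite{KS} and Coppersmith \cite{Cop}, and compare Gallagher's larger sieve \cite{Gal}.  Solutions of $n!=P(y)$ with nearby $n$ are roots modulo a common factorial, but they exceed this threshold.  The new observation is that one prime can pay for the excess.  Roots modulo $2^v$ occupy at most $d$ classes modulo roughly $2^{v/(d-1)}$, whereas the threshold accounts only for $2^{v/d}$.  Since $v$ is about $n$, the surplus covers a range of $n$ of length comparable to $n/\log n$.

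Besides the prime number theorem and the Erd\H{o}s--Tur\'an inequality, we quote two results.  Write $e(t)=e^{2\pi it}$.  The first is van der Corput's test \cite[Theorems~5.9 and 5.13]{Tit}: if $k\geq2$, $f$ is real and smooth, and $\mu\leq|f^{(k)}|\leq\eta\mu$ on an interval $I$ of length $L\geq1$, then
\begin{equation}\label{eq:vdc}
 \sum_{m\in I}e(f(m))\ll_k
 \eta^{2^{2-k}}L\mu^{1/(2^k-2)}+L^{1-2^{2-k}}\mu^{-1/(2^k-2)}.
\end{equation}
The second, needed only for Corollary~\ref{cor:hilbert}, is a standard consequence of Siegel's theorem \cite[Chapter~9]{Serre}.  For $F$ as in that corollary there are finitely many rational functions $\varphi$ over $\Q$, each of degree at least two and with at most two distinct poles on $\mathbb P^1$, such that all but finitely many integers $t$ with $F(t,Y)$ reducible belong to one of the sets $\varphi(\Q)$.

The letter $p$ denotes a prime, and the valuation $v_p$ is extended to $\overline{\Q}_p$ with $v_p(p)=1$.  We write $\log_2$ for the logarithm to base two and $\|t\|$ for the distance from $t$ to $\Z$.

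\section{Small roots and a dominant prime}

In this section $Q\in\Z[Y]$ is monic of degree $d\geq2$, $q$ is a positive integer, and $B,M\geq1$.  Put
\[
 \mathcal Y=\{y\in\Z:\ |y|\leq B,\quad q\mid Q(y),\quad |Q(y)|\leq Mq\}.
\]
The following is the classical determinant argument for small roots, with one prime treated separately.

\begin{lemma}[Vandermonde inequality]\label{lem:vandermonde}
Let $u\geq0$ be an integer and suppose that
\[
 \sigma:=(du-v_p(q))\log p-\log M>0.
\]
Then each residue class modulo $p^u$ contains at most $d+2d^2\log(3B)/\sigma$ elements of $\mathcal Y$.
\end{lemma}

\begin{proof}
Let $y_1,\ldots,y_k$ be distinct elements of $\mathcal Y$ in one class; thus $k\leq3B$.  For $0\leq j<k$ write $j=dt_j+r_j$ with $0\leq r_j<d$, and put $T=\sum_jt_j$.  Since $0\leq\sum_jr_j\leq k(d-1)/2$, we have
\[
 \frac{k(k-d)}2\leq dT\leq\binom k2.
\]
The polynomial $Y^{r_j}Q(Y)^{t_j}$ is monic of degree $j$, so
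\[
 \Delta:=\prod_{i<i'}(y_{i'}-y_i)=\det\bigl(y_i^{r_j}Q(y_i)^{t_j}\bigr)_{i,j}.
\]
The determinant shows that $\Delta/q^T$ is an integer of absolute value at most $k!\,B^{(d-1)k}M^T\leq(3B)^{dk}M^T$.  The product shows that $\Delta\neq0$ and $v_p(\Delta)\geq u\binom k2\geq udT$.  Comparing the power of $p$ in $\Delta/q^T$ with its size gives $\sigma T\leq dk\log(3B)$.  Now use the lower bound for $T$.
\end{proof}

Let $\lambda_p=\lambda_p(Q)\geq0$ be the minimum of $v_p(\alpha-\beta)$ over pairs of roots of $Q$ in $\overline{\Q}_p$.  It is infinite exactly when all the roots coincide.  The behaviour of $Q$ changes at the valuation $d\lambda_p$.

\begin{lemma}[Local alternatives]\label{lem:local}
The following assertions hold.
\begin{enumerate}
 \item If $v\geq d\lambda_p$ is an integer, then the integers $y$ with $p^v\mid Q(y)$ lie in at most $d$ classes modulo $p^u$, where $u=\lceil(v-\lambda_p)/(d-1)\rceil$.
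 \item If $p\nmid d$, $y\in\Z$ and $v_p(Q(y))<d\lambda_p$, then $d\mid v_p(Q(y))$.
 \item For $s\geq2$ and $y\geq0$,
 \[
  v_2\bigl((y+1)\cdots(y+s)\bigr)\leq s+\max_{1\leq j\leq s}v_2(y+j).
 \]
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), choose a root $\alpha$ maximizing $v_p(y-\alpha)$.  By the ultrametric inequality, some root $\beta$ has $v_p(\alpha-\beta)=\lambda_p$, and then $v_p(y-\beta)\leq\lambda_p$.  Hence $v\leq(d-1)v_p(y-\alpha)+\lambda_p$.  Two integers assigned to the same $\alpha$ are therefore congruent modulo $p^u$.

For (2), let $c$ be the mean of the roots, counted with multiplicity.  It is rational, and $v_p(c-\alpha)\geq\lambda_p$ for every root $\alpha$ because $p\nmid d$.  The hypothesis forces $v_p(y-c)<\lambda_p$.  Thus $v_p(y-\alpha)=v_p(y-c)$ for every root, and $v_p(Q(y))=d\,v_p(y-c)$.

For (3), let $j_0$ attain the maximum.  For $j\neq j_0$ we have $v_2(y+j)\leq v_2(j-j_0)$.  These terms sum to at most $v_2((j_0-1)!\,(s-j_0)!)\leq v_2((s-1)!)\leq s$.
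\end{proof}

\begin{proposition}[Gap principle]\label{prop:gap}
The following bounds hold.
\begin{enumerate}
 \item If $g:=v_p(q)-d\lambda_p>0$ and $M\leq p^{g/(2d)}$, then $|\mathcal Y|\ll_d1+\log(3B)/g$.
 \item If $s\geq2$ and $v:=v_2(q)\geq8s$, then there are $O(s^2+s(\log q)/v)$ integers $y\geq0$ such that $(y+1)\cdots(y+s)$ is a multiple of $q$ not exceeding $2^{sv/8}q$.  The implied constant is absolute.
\end{enumerate}
\end{proposition}

\begin{proof}
For (1), apply Lemma~\ref{lem:local}(1) with $v=v_p(q)$.  The resulting $u$ satisfies $du-v\geq g/(d-1)$, so $\sigma\geq g(\log p)/(2d)$.  Apply Lemma~\ref{lem:vandermonde} in each of the $d$ classes.

For (2), take $Q=(Y+1)\cdots(Y+s)$, $M=2^{sv/8}$ and $B=(Mq)^{1/s}$.  By Lemma~\ref{lem:local}(3), the integers in question lie in $s$ classes modulo $2^u$, where $u=v-s$.  We have $su-v=(s-1)v-s^2\geq3sv/8$, so $\sigma\geq(sv/4)\log2$.  Also $\log(3B)\ll v+(\log q)/s$.  Each class therefore contains $O(s+(\log q)/v)$ of the integers.
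\end{proof}

\section{Factorials as polynomial values}

We first reduce to monic polynomials.  If $P\in\Z[Y]$ has degree $d$ and leading coefficient $a$, then
\begin{equation}\label{eq:monic}
 Q(Y)=a^{d-1}P(Y/a)
\end{equation}
is monic and integral.  An equation $P(z)=c\,n!$ with $c\in\Z\setminus\{0\}$ becomes $Q(az)=a^{d-1}c\,n!$.  Here $az$ is an integer even if $z$ is only assumed rational.

For monic $Q\in\Z[Y]$ of degree $d\geq2$, a nonzero integer $b$, and a large integer $N$, define
\[
 \cN(Q,b)=\{n\in[N,2N]:\ Q(y)=b\,n!\text{ for some integer }|y|\leq N^{5N}\}.
\]

\begin{lemma}[Solutions beyond the threshold]\label{lem:beyond}
Let $n_0\geq1$ and $W\geq p$ be integers, and suppose that $v_p(b\,n_0!)\geq d\lambda_p(Q)$.  Then
\[
 \#\{n\in\cN(Q,b):n\geq n_0+W\}\ll_d\frac{p^2N}{W}(\log N)^2.
\]
\end{lemma}

\begin{proof}
Let $V=2^jW\leq2N$ with $j\geq0$, and consider $n\in[n_0+V,n_0+2V)$.  Put
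\[
 H=\left\lfloor\frac{V\log p}{4dp\log(2N)}\right\rfloor,
\]
and cover this range by $O_d(p\log N)$ windows $[n_1,n_1+H]$ with integers $n_1\geq n_0+V$.

In one window take $q=|b|\,n_1!$, $M=(2N)^H$ and $B=N^{5N}$.  Then
\[
 g=v_p(q)-d\lambda_p\geq\lfloor V/p\rfloor\geq\frac V{2p},
 \qquad M\leq p^{V/(4dp)}\leq p^{g/(2d)}.
\]
Distinct elements of $\cN(Q,b)$ in the window give distinct elements of $\mathcal Y$.  By Proposition~\ref{prop:gap}(1), their number is $O_d(pN(\log N)/V)$.  Multiply by the number of windows and sum over $j$.
\end{proof}

\begin{proposition}[A fixed polynomial]\label{prop:fixed}
Fix $P\in\Z[Y]$ of degree at least two and a nonzero integer $c$.  There are $O_{P,c}((\log N)^3)$ integers $n\leq N$ with $c\,n!\in P(\Q)$.
\end{proposition}

\begin{proof}
By \eqref{eq:monic}, it suffices to treat $Q(y)=b\,n!$ with $Q$ monic and $y\in\Z$.  If all roots of $Q$ coincide, then $b\,n!$ is a $d$th power.  This is impossible for large $n$, since a prime in $(n/2,n]$ divides it exactly once.

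Otherwise $\lambda_2$ is finite.  For large $N$, every solution $n\in[N,2N]$ lies in $\cN(Q,b)$, and Lemma~\ref{lem:beyond} applies with $p=2$ and $n_0=W=\lfloor N/2\rfloor$.  It gives $O_d((\log N)^2)$ solutions in $[N,2N]$.  Sum over dyadic intervals.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:hilbert}]
We count the $n$ with $n!\in\varphi(\Q)$ for each function $\varphi$ supplied by Siegel's theorem.  If $\varphi$ has one pole, a fractional linear substitution over $\Q$ makes it a polynomial, and Proposition~\ref{prop:fixed} applies.

Suppose that $\varphi$ has two poles.  Over the field $\mathbb K$ of degree at most two that they generate, we can write $\varphi=L(w)$.  Here $w$ is a fractional linear function of the variable, and $L\in\mathbb K[w,w^{-1}]$ has terms of both positive and negative degree.  If $L(w)\in\Z$, then $w$ and $1/w$ have bounded denominators, so $w$ generates one of finitely many fractional ideals.  This leaves finitely many $w$ unless $\mathbb K$ is real quadratic.  In that case $w=\gamma\xi^k$, where $\xi$ is a fundamental unit and $\gamma$ lies in a finite set.

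If $L(w)=n!$ with $n\in[N,2N]$, then $|k|\ll N\log N$.  Embed $\mathbb K$ in $\overline{\Q}_2$.  Since $v_2(w)$ is bounded and $v_2(n!)\gg N$, some root $\alpha$ of $L$ satisfies $v_2(w-\alpha)\gg N$.  Two solutions with the same $\gamma$ and $\alpha$ would give $v_2(\xi^j-1)\gg N$ with $0<|j|\ll N\log N$.  Lifting the exponent gives $v_2(\xi^j-1)\leq v_2(j)+O(1)$, a contradiction for large $N$.  Each dyadic interval therefore contains $O(1)$ solutions.
\end{proof}

\section{Uniformity in the coefficients}

When the coefficients are large, no small prime need have reached the threshold in Lemma~\ref{lem:beyond}.  Lemma~\ref{lem:local}(2) then prescribes $v_p(n!)$ modulo $d$ for many primes, and we show that this is also a strong restriction.  Equidistribution of $n/p^j$ was used to control such valuations in \cite{MRSTT}.  A positivity argument lets us sum over all integers instead of primes.

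Fix an integer $J\geq2$, let $N$ be large, and put
\[
 Z=N^{1/(J+1/2)}.
\]
Implied constants in the next two lemmas may depend on $d$ and $J$.  The variable $m$ runs over the integers of $(Z,2Z]$.

\begin{lemma}[Reciprocal phases]\label{lem:phases}
There is $\delta=\delta(J)>0$ with the following property.  If $c_1,\ldots,c_J$ are real and $C:=\max_j|c_j|Z^{-j}$ lies in $[Z^{1/2},Z^J]$, then
\[
 \sum_me\Bigl(\sum_{j=1}^Jc_jm^{-j}\Bigr)\ll Z^{1-\delta}.
\]
\end{lemma}

\begin{proof}
Choose $k$ with $Z^{-3/2}\leq CZ^{-k}<Z^{-1/2}$; then $2\leq k\leq J+1$.  The $k$th derivative of the phase at $t$ is $t^{-k}G(Z/t)$, where $G$ is a real polynomial of degree at most $J$ whose largest coefficient has size $\asymp C$.

Let $\gamma=Z^{-2^{-k-2}}$.  Factoring $G$ over $\mathbb C$ shows that a point $z\in[1/2,1]$ with $|G(z)|<\gamma C$ lies within $O(\gamma^{1/J})$ of a root.  Such points account for $O(Z\gamma^{1/J})$ values of $m$.  The remaining range consists of $O(1)$ intervals, on each of which \eqref{eq:vdc} applies with $\mu\asymp\gamma CZ^{-k}$ and $\eta\asymp\gamma^{-1}$.  Since $2^{k-1}\leq2^k-2\leq2^k$, these intervals contribute
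\[
 \ll\gamma^{-1}\bigl(Z^{1-2^{-k-1}}+Z^{1-2^{-k}}\bigr)\ll Z^{1-2^{-k-2}}.
\]
We may take $\delta=2^{-J-3}/J$.
\end{proof}

\begin{lemma}[Prescribed exponents]\label{lem:prescribed}
Let $\mathcal A$ be a set of integers in $[N,2N]$.  Suppose that, for each prime $p\in(Z,2Z]$, the residue of $v_p(n!)$ modulo $d$ is the same for all $n\in\mathcal A$.  Then $|\mathcal A|\ll Z^3$.
\end{lemma}

\begin{proof}
Put $K=\lceil(\log N)^4\rceil$ and $V_m(n)=\sum_{j=1}^J\lfloor n/m^j\rfloor$.  As $Z^{J+1}>2N$, Legendre's formula gives $V_p(n)=v_p(n!)$ for the primes under consideration.  We claim that
\begin{equation}\label{eq:correlation}
 \sum_me\Bigl(\frac{V_m(n)-V_m(n')}d\Bigr)\ll\frac Z{(\log N)^2}
\end{equation}
whenever $n,n'\in[N,2N]$ and $Z^2\leq|n-n'|\leq N/(2K)$.

Write $e(\lfloor t\rfloor/d)=e(t/d)\phi(t)$, where $\phi(t)=e(-\{t\}/d)$.  Let $\phi_K$ be the Fej\'er mean of $\phi$ with frequencies $|l|<K$.  Its values and coefficients have modulus at most one, and $\phi_K(t)=\phi(t)+O(K^{-1/2})$ when $\|t\|\geq K^{-1/2}$.  For $1\leq j\leq J$ and $1\leq l\leq K$, Lemma~\ref{lem:phases} applies to the phase $ln/m^j$.  By the Erd\H{o}s--Tur\'an inequality, only $O(ZK^{-1/2})$ values of $m$ have $\|n/m^j\|<K^{-1/2}$, and likewise for $n'$.  We may thus replace every $\phi$ in \eqref{eq:correlation} by $\phi_K$ with an acceptable error.

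Expanding gives at most $(2K)^{2J}$ sums as in Lemma~\ref{lem:phases}, with
\[
 c_j=(l_j+1/d)n-(l_j'+1/d)n',\qquad |l_j|,|l_j'|<K.
\]
If $l_1=l_1'$, then $|c_1|\geq|n-n'|/d\geq Z^2/d$.  Otherwise $|c_1|\geq N-K|n-n'|\geq N/2$.  Also $|c_j|\leq4KN$ for every $j$.  Hence $Z^{1/2}\leq C\leq Z^J$ in all cases, and \eqref{eq:correlation} follows.

Now suppose that $n_1,\ldots,n_h\in\mathcal A$ lie in an interval of length $N/(2K)$ and are pairwise at least $Z^2$ apart.  Then
\[
 \frac{h^2Z}{\log N}
 \ll\sum_{Z<p\leq2Z}\Bigl|\sum_ie\Bigl(\frac{V_p(n_i)}d\Bigr)\Bigr|^2
 \leq\sum_m\Bigl|\sum_ie\Bigl(\frac{V_m(n_i)}d\Bigr)\Bigr|^2
 \ll hZ+\frac{h^2Z}{(\log N)^2}.
\]
Thus $h\ll\log N$.  Covering $[N,2N]$ by $O(K)$ such intervals gives $|\mathcal A|\ll KZ^2\log N\ll Z^3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The first bound is contained in Proposition~\ref{prop:fixed}.  For the second, choose $J$ so that $Z^3\leq N^\varepsilon$.  It suffices to count the solutions $n\in[N,2N]$ when $N$ is large in terms of $d$ and $\varepsilon$, and we may assume that there are more than $d$ of them.

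For each solution choose $z_n\in\Z$ with $P(z_n)=n!$.  Translate the variable so that $z_{n_1}=0$ for one solution $n_1$.  For every other solution, $z_n$ divides the nonzero integer $n!-n_1!$, so $|z_n|\leq(2N)!$.  Lagrange interpolation at $d+1$ of these distinct integers bounds the leading coefficient by $|a|\leq(d+1)(2N)!$.  Therefore $|az_n|\leq N^{5N}$, and all our solutions belong to $\cN(Q,b)$, with $Q$ as in \eqref{eq:monic} and $b=a^{d-1}$.

Let $n_0$ be the least positive integer such that $v_p(b\,n_0!)\geq d\lambda_p(Q)$ for some prime $p\in(Z,2Z]$, with $n_0=\infty$ if there is none.  For a solution $n<n_0$, Lemma~\ref{lem:local}(2) gives $v_p(n!)\equiv-v_p(b)\pmod d$ at every such prime.  By Lemma~\ref{lem:prescribed}, there are $O_{d,\varepsilon}(Z^3)$ of these solutions.

Put $W=\lceil Z\sqrt N\rceil$.  At most $W$ solutions lie in $[n_0,n_0+W)$.  By Lemma~\ref{lem:beyond}, there are $O_d(Z\sqrt N(\log N)^2)$ solutions with $n\geq n_0+W$.  The three ranges together contribute $O_{d,\varepsilon}(N^{1/2+\varepsilon})$.
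\end{proof}

\section{Long blocks and products of factorials}

To apply Proposition~\ref{prop:gap}(2), we must first know that the later block is short.  Bounds of this kind for factorial equations go back to Erd\H{o}s; see \cite{BR}.  We derive what we need from a familiar form of the Sylvester--Erd\H{o}s argument.

\begin{lemma}[A large prime factor]\label{lem:sylvester}
Fix $K\geq1$.  For all large $s$ and all $y\geq0$, the product $(y+1)\cdots(y+s)$ has a prime factor greater than $\min(y,Ks)$.
\end{lemma}

\begin{proof}
Suppose that all its prime factors are at most $Ks$, and write $y+s=se^\tau$.  No prime power dividing $\binom{y+s}s$ exceeds $y+s$, so
\[
 e^{\tau s}\leq\binom{y+s}s\leq(se^\tau)^{\pi(Ks)}.
\]
Since $\pi(Ks)\leq2Ks/\log s$ for large $s$, this gives $\tau\leq4K$.  The prime number theorem now supplies a prime in $(y,y+s]$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:blocks}]
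We begin with (2).  By dyadic summation we may restrict to $R\leq r<2R$.  If $R\leq(\log N)^{3/2}$, the trivial bound $O(NR)$ suffices, so assume otherwise.

Let $m$ be the common value in \eqref{eq:blocks}.  It is divisible by $r!$, and $y+s\leq sm^{1/s}\leq sN^{r/s}$.  Lemma~\ref{lem:local}(3) gives
\[
 r-\log_2r-1\leq v_2(m)\leq s+\log_2s+\frac rs\log_2N.
\]
As $s\leq r/2$, it follows that $s\leq4\log_2N$.

Fix $s$ and put $H=\lfloor sR/(100\log_2N)\rfloor$, so that $1\leq H\leq R/25$.  Round $x$ up and $x+r$ down to multiples $x'$ and $x''$ of $H$, and let $q=(x'+1)\cdots x''$.  Then $q\mid m$, and
\[
 v=v_2(q)\geq R/3\geq8s,\qquad
 m/q\leq N^{2H}\leq2^{sv/8},\qquad \log q\leq2R\log N.
\]
By Proposition~\ref{prop:gap}(2), each pair $(x',x'')$ accounts for $O(s\log N)$ values of $m$.  There are $O(NR/H^2)$ pairs, so this $s$ contributes $O(N(\log N)^3/(sR))$.  Summing over $s\leq4\log_2N$ proves (2).

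For (1), take $x=0$, $r=n\in[R,2R)$ and $N=2R$, with $R$ large.  Every prime factor of the later block is at most $n\leq y$, so Lemma~\ref{lem:sylvester} with $K=2$ excludes $s>n/2$.  The preceding argument now applies with $x'=0$, and there are only $O(R/H)=O((\log N)/s)$ choices for $x''$.  Each $s$ contributes $O((\log N)^2)$, and the dyadic interval contributes $O((\log N)^3)$.  Summing over dyadic intervals proves (1).
\end{proof}

Products of factorials are too numerous to treat one at a time, but they can be grouped around a few common divisors.  The proof adapts the usual covering of functions of bounded variation by step functions.

\begin{lemma}[Common divisors]\label{lem:cover}
Let $\varepsilon>0$.  For each integer $S\geq2$ there is a set $\cQ_S$ of at most $S^{O_\varepsilon(1)}$ positive integers with the following property.  Every $m=\prod_ia_i!$ with $a_i\geq2$ and $\sum_ia_i=S$ has a divisor $q\in\cQ_S$ such that $m\leq2^{\varepsilon S}q$.
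\end{lemma}

\begin{proof}
Let $T\geq2$ be an integer, to be chosen in terms of $\varepsilon$; implied constants below are absolute.  Let $\ell$ run over the prime powers up to $S$, and put $V(\ell)=\sum_i\lfloor a_i/\ell\rfloor$.  Then $v_p(m)=\sum_jV(p^j)$ and $\log m=\sum_\ell\Lambda(\ell)V(\ell)$.

Define $\phi(t)=\lfloor t\rfloor/t$ for $0<t<T$ and $\phi(t)=1-1/t$ for $t\geq T$.  Its total upward variation is $\sum_{j\leq T}1/j\leq T$.  Hence $\phi=\phi_1-\phi_2$, where both $\phi_\nu$ are nondecreasing with values in $[0,T]$.  The functions
\[
 G_\nu(\ell)=\sum_ia_i\phi_\nu(a_i/\ell)\qquad(\nu=1,2)
\]
are nonincreasing with values in $[0,TS]$.  Put $G=G_1-G_2$.  The difference $\lfloor t\rfloor-t\phi(t)$ lies in $[0,1]$ and vanishes for $t<T$.  Thus $G(\ell)/\ell\leq V(\ell)$, and Chebyshev's estimate gives
\begin{equation}\label{eq:first-error}
 \sum_\ell\Lambda(\ell)\Bigl(V(\ell)-\frac{G(\ell)}\ell\Bigr)
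 \leq\sum_i\sum_{\ell\leq a_i/T}\Lambda(\ell)\ll\frac ST.
\end{equation}

Give $\ell$ the weight $\Lambda(\ell)/\ell$; the total weight is $O(\log S)$.  Greedily partition the prime powers into $O(T^2\log S)$ consecutive runs, each of which is a singleton or has weight at most $T^{-2}$.  This partition does not depend on $m$.  Let $\omega=S/(T\log S)$.  On each run, replace $G_1$ by its minimum rounded down to a multiple of $\omega$, and $G_2$ by its maximum rounded up to a multiple of $\omega$.  The resulting difference $\widetilde G$ satisfies $\widetilde G\leq G$.  The oscillations of each $G_\nu$ on the runs sum to at most $TS$, so
\begin{equation}\label{eq:second-error}
 \sum_\ell\frac{\Lambda(\ell)}\ell\bigl(G(\ell)-\widetilde G(\ell)\bigr)
 \ll T^{-2}\cdot TS+\omega\log S\ll\frac ST.
\end{equation}
Each rounded function is a monotone sequence with $O(T^2\log S)$ terms and $O(T^2\log S)$ possible levels.  There are therefore $S^{O(T^2)}$ possibilities for $\widetilde G$.

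To each of them attach the integer
\[
 q=\prod_{\ell=p^j\leq S}p^{\max(0,\lceil\widetilde G(\ell)/\ell\rceil)}.
\]
Since $V(\ell)$ is a nonnegative integer not less than $\widetilde G(\ell)/\ell$, we have $q\mid m$.  By \eqref{eq:first-error} and \eqref{eq:second-error}, $\log(m/q)\ll S/T$.  Choose $T$ sufficiently large.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:products}]
In the notation of Lemma~\ref{lem:cover}, we have $v_2(m)\geq S/3$ and $\log m\leq S\log S$.  If $\varepsilon\leq1/16$, the divisor $q$ consequently satisfies
\begin{equation}\label{eq:q-size}
 v_2(q)\geq S/4,\qquad \log q\leq S\log S.
\end{equation}

First suppose that $P(y)=m$ with $|y|\leq X$, so that $S\ll_P\log X$.  Bounded $S$ contribute $O_P(1)$ values of $y$.  For larger $S$, pass to $Q(ay)=bm$ by \eqref{eq:monic}, and take $\varepsilon=1/(16d)$.  For each relevant $q\in\cQ_S$, apply Proposition~\ref{prop:gap}(1) with $p=2$, modulus $|b|q$, $M=2^{\varepsilon S}$ and $\log B\ll_PS\log S$.  Its hypotheses hold because $\lambda_2(Q)$ is finite and hence $g\geq S/5$ for large $S$.  It gives $O_P(\log S)$ values of $y$.  Summing over $q$ and $S$ proves the assertion about $P$.

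Now consider \eqref{eq:hickerson} with $n$ large, and write
\[
 s=n-a_1\geq2,\qquad m=a_2!\cdots a_t!=(a_1+1)\cdots(a_1+s),\qquad S=a_2+\cdots+a_t.
\]
Lemma~\ref{lem:local}(3) gives $S\leq3(s+\log_2n)$.  Every prime factor of $m$ is at most $a_2\leq\min(a_1,S)$.  If $s\geq\log_2n$, then $S\leq6s$, contrary to Lemma~\ref{lem:sylvester} with $K=6$.  Thus $s<\log_2n$ and $S<6\log_2n$.  In particular $a_1>n/2$, and
\[
 s\log(n/2)\leq\log m\leq S\log(6\log_2n),
\]
which gives $s\leq S/32$.

Take $\varepsilon=1/16$.  By \eqref{eq:q-size}, $v=v_2(q)$ satisfies $v\geq8s$ and $m/q\leq2^{S/16}\leq2^{sv/8}$.  Proposition~\ref{prop:gap}(2) allows $O(s^2+s\log S)$ values of $a_1$ for each triple $(S,s,q)$.  There are $(\log X)^{O(1)}$ triples, and $n=a_1+s$.
\end{proof}

\end{document}
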